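\documentclass[11pt]{article}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\G{\mathbf{G}}
\def\Heis{\mathbf{H}}

\def\proof{\par\medskip\noindent {\bf Proof.}{\hskip1em}}
\def\qed{~\vrule height .9ex width .8ex depth -.1ex}

\def\eps{\epsilon}
\def\vol{\mathrm{vol}}
\def\diam{\mathrm{diam}}
\def\dv{\mathop{\mathrm{div}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\Hess{\mathop{\mathrm{Hess}}\nolimits}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ques}{Question}

\title{Small Riemannian manifolds all of whose minimal hypersurfaces are large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}
{\small
ABSTRACT: Every closed manifold of dimension at least 3 carries metrics of volume 1 and arbitrarily small diameter in which all closed minimal hypersurfaces have arbitrarily large area.
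\par\medskip
R\'ESUM\'E : Toute vari\'et\'e ferm\'ee de dimension au moins 3 porte des m\'etriques de volume 1 et de diam\`etre arbitrairement petit dont toutes les hypersurfaces minimales ferm\'ees ont une aire arbitrairement grande.}
\end{quote}

\section{Introduction}

\subsection{The problem}

Let $(M,g)$ be a closed connected Riemannian $n$-manifold. Min-max theory provides a closed minimal hypersurface in $M$, possibly with a small singular set, \cite{Pitts}, \cite{SchoenSimon}. Denote by $A(M,g)$ the infimum of the areas of all such hypersurfaces.

\begin{ques}\label{Q}
For which manifolds $M$ can $A(M,g)$ be bounded from above in terms of the volume and the diameter of $g$ alone?
\end{ques}

When $n=2$, minimal hypersurfaces are closed geodesics, and either the area or the diameter gives a bound. This is due to Croke \cite{Croke} for the sphere and follows from systolic inequalities for the other surfaces, see \cite{GromovFilling}. In the latter paper Gromov asked for a bound on the shortest closed geodesic in higher dimensions. Question \ref{Q} is the version of his problem in codimension 1.

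Nabutovsky and Rotman showed that the volume, or the diameter, bounds the least mass of a stationary 1-cycle in any closed manifold, \cite{NR04}. They took up minimal surfaces and hypersurfaces in \cite{NR06}. The bounds they obtained there require the vanishing of some homology groups, and involve the homological filling functions of $g$ in addition to its volume or diameter.

A bound in terms of volume holds if the Ricci curvature is bounded below, or if the conformal class is fixed, see Glynn-Adey and Liokumovich \cite{GL} and, for nonnegative Ricci curvature, Sabourau \cite{Sabourau}.

These bounds are really bounds on a min-max width. It is known that the volume does not control the width in general, \cite{BuragoIvanov}, \cite{Guth}, and that volume and diameter together do not control it on $S^3$, \cite{PS}. This does not answer Question \ref{Q}, since a manifold of large width may well contain small minimal hypersurfaces.

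Lower bounds valid for all minimal submanifolds have been available for special metrics, such as locally symmetric ones, \cite{FL}, or homogeneous ones. In particular, the case $M=S^3$ of Question \ref{Q} can be decided by putting known results together. A Berger sphere contains no embedded stable minimal surface, so its least area is its width, by Mazet and Rosenberg \cite{MR} (see also Song \cite{Song}). At volume 1, this width tends to infinity as the fibers get longer, compare Ambrozio and Montezuma \cite{AM}. But such examples cannot be carried over to other manifolds by the usual connected sum, as is done for eigenvalues in \cite{CD}. The thin neck and the shrunken summand create minimal hypersurfaces of small area.

\subsection{The result}

The answer to Question \ref{Q} is: for surfaces only (we disregard the circle).

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $n\geq 3$, and let $L>0$. There exists a smooth Riemannian metric on $M$, of volume $1$ and diameter at most $1/L$, in which every closed hypersurface with mean curvature at most $L$ in absolute value has area at least $L$. In particular, this applies to all closed minimal hypersurfaces.
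\end{thm}

The manifold need not be orientable. Hypersurfaces may be immersed, one-sided or singular: the theorem holds for integral varifolds, see Definition \ref{hyp}. Thus the filling functions cannot be removed from the codimension 1 bounds of \cite{NR06}, and no topological assumption can replace the geometric assumptions of \cite{GL} and \cite{Sabourau}.

The starting point is the idea with which Nardulli and Pansu produced a discontinuous isoperimetric profile, \cite{NP}. Stretch the Heisenberg group by a factor $1/\eps$ along its center. Distances stay below the Carnot-Carath\'eodory distance, volumes are multiplied by $1/\eps$, and the Carnot-Carath\'eodory isoperimetric inequality bounds areas from below by the same factor $1/\eps$. A homothety with the same effect on volumes would multiply areas by $\eps^{-(n-1)/n}$ only.

Two things must be added. First, an isoperimetric inequality says nothing about a hypersurface which encloses little volume, or none. We thicken such a hypersurface by taking the union of its small left translates. If the mean curvature is bounded, this creates volume and hardly any boundary area, and the inequality applies. The outcome is Theorem \ref{growth}, a lower bound with the sharp exponent for the area growth of minimal hypersurfaces in Carnot groups. For instance, every properly immersed minimal surface in $\mathrm{Nil}_3$ has at least cubic area growth.

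Second, an arbitrary manifold is not modelled on the Heisenberg group. We use this geometry only near finitely many circles. The rest of $M$ is swept out by strictly mean convex hypersurfaces, and the maximum principle forces every closed minimal hypersurface to come close to one of the circles.

Both steps are specific to codimension 1, and the first one uses exact homogeneity. We leave the following open.

\begin{ques}
Let $2\leq k\leq n-2$. Does the volume of a closed Riemannian $n$-manifold bound the least mass of a stationary integral $k$-varifold?
\end{ques}

\begin{ques}
Does Theorem \ref{growth} have an analogue for the Riemannian approximations of an arbitrary compact contact sub-Riemannian manifold?
\end{ques}

\section{Minimal hypersurfaces in Carnot groups}

\subsection{Hypersurfaces of bounded mean curvature}

\begin{defi}\label{hyp}
A \emph{hypersurface} in an open subset $\Omega$ of a Riemannian $n$-manifold is a nonzero integral $(n-1)$-varifold in $\Omega$. We write $\Sigma$ both for the varifold and for its support, a closed subset of $\Omega$, and $\mu$ for its area measure. It has \emph{mean curvature at most $h$} if
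\[
\Big|\int \dv_\Sigma X\,d\mu\Big|\leq h\int|X|\,d\mu
\]
for all smooth vector fields $X$ with compact support in $\Omega$. It is \emph{minimal} if one can take $h=0$.
\end{defi}

A properly immersed smooth hypersurface qualifies if the sum of its principal curvatures lies in $[-h,h]$.

We use the following consequence of the monotonicity formula, \cite{Allard}, \cite[\S 17]{Simon}. In a complete manifold with bounded curvature and positive injectivity radius, there is $r_0>0$ such that, if $p\in\Sigma$, $t\leq r_0$, and $\Sigma$ has mean curvature at most $1/t$ in $B(p,t)$, then
\begin{equation}\label{mono}
\mu(B(p,t))\geq c_n t^{n-1}.
\end{equation}
The radius $r_0$ depends on the manifold, but $c_n>0$ depends only on $n$.

For a smooth function $\phi$, let $H(\phi)=\dv(\nabla\phi/|\nabla\phi|)$ denote the mean curvature of its level sets, defined where $d\phi\neq0$. The next lemma is the maximum principle in the form given by White, \cite{White}. We recall the short proof.

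\begin{lem}[Maximum principle]\label{max}
Let $\Sigma$ have mean curvature at most $h$. Let $\phi$ be a smooth function whose restriction to $\Sigma$ has a local maximum at $q$. Then there is a hyperplane $\Pi$ in the tangent space at $q$ such that
\[
\tr_\Pi\Hess\phi\leq h|\nabla\phi(q)|.
\]
If $d\phi(q)\neq 0$, then $H(\phi)(q)\leq h$.
\end{lem}

\proof
Suppose there is no such hyperplane. After subtracting $d(q,\cdot)^4$ from $\phi$, we find a small closed ball $B$ around $q$ in which $\tr_\Pi\Hess\phi>h|\nabla\phi|$ for all hyperplanes $\Pi$, and a number $t<\phi(q)$ such that $\phi<t$ on $\Sigma\cap\partial B$. Let $\psi$ be smooth, nondecreasing, and zero exactly on $(-\infty,t]$. Let $X$ be the field $\psi(\phi)\nabla\phi$, multiplied by a cutoff supported inside $B$ and equal to 1 near $\Sigma\cap B\cap\{\phi\geq t\}$. Then $\dv_\Sigma X\geq h|X|$ on $\Sigma$, with strict inequality near $q$. This is a contradiction.

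Now apply the first statement to $e^{k\phi}$. We get hyperplanes $\Pi_k$ with
\[
\tr_{\Pi_k}\Hess\phi+k\,|d\phi_{|\Pi_k}|^2\leq h|\nabla\phi(q)|.
\]
If $d\phi(q)\neq0$, then $\Pi_k$ tends to $\ker d\phi$ as $k\to\infty$. Since $\tr_{\ker d\phi}\Hess\phi=|\nabla\phi|H(\phi)$, the second statement follows. \qed

\subsection{Isoperimetry in Carnot groups}

A Carnot group $\G$ is a simply connected nilpotent Lie group whose Lie algebra splits as $V_1\oplus\dots\oplus V_\ell$, with $[V_1,V_j]=V_{j+1}$ and $V_{\ell+1}=0$. Let $n\geq2$ be its dimension and $Q=\sum j\dim V_j$ its homogeneous dimension. The automorphism $\delta_t$ multiplies $V_j$ by $t^j$.

Fix any left-invariant Riemannian metric $g$. We identify $\G$ with its Lie algebra by the exponential map, and write $|x|$ for the Euclidean norm defined by $g$ at the origin. Thus $x^{-1}=-x$, and the volume element of $g$ is a Lebesgue measure $dx$. Throughout this section, $c$ and $C$ are positive constants which, unless otherwise stated, depend only on $(\G,g)$. Put
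\[
g_\eps=\eps^2\,\delta_{1/\eps}^*g,\qquad 0<\eps\leq1 .
\]
This metric is left-invariant, it agrees with $g$ on $V_1$, and its volume element is $\eps^{n-Q}dx$. Its distance, balls and gradient are denoted by $d_\eps$, $B_\eps$ and $\nabla_\eps$. Let $d_c$ be the Carnot-Carath\'eodory distance, obtained by minimizing the length of curves tangent to the left translates of $V_1$. By homogeneity of $d_c$ under $\delta_t$,
\begin{equation}\label{dist}
d_\eps\leq d_c,\qquad d_c(0,x)\leq C|x|^{1/\ell}\quad\textrm{for }|x|\leq1 .
\end{equation}
Since $\eps\,\delta_{1/\eps}$ multiplies each $V_j$ by a factor at least 1,
\begin{equation}\label{below}
g_\eps\geq c\,g .
\end{equation}
For $t\geq\eps$, the ball $B_\eps(0,t)$ is the image under $\delta_t$ of $B_{\eps/t}(0,1)$, which lies in a fixed bounded set by (\ref{below}). Hence
\begin{equation}\label{ball}
\int_{B_\eps(p,t)}dx\leq Ct^Q\qquad\textrm{for }t\geq\eps .
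\end{equation}

We need the Carnot-Carath\'eodory isoperimetric inequality in its functional form: for compactly supported Lipschitz functions $v$,
\[
\|v\|_{Q/(Q-1)}\leq C\int|dv_{|V_1}|\,dx ,
\]
the norm being taken with respect to $dx$. It is due to Pansu \cite{Pansu} for the Heisenberg group and to Varopoulos in general, see \cite[Chapter IV]{VSC}. (For the Heisenberg group the best constant is the subject of the recent preprint \cite{CKL}; any constant will do here.) As in \cite{NP}, this one inequality serves all the metrics $g_\eps$ at once. Indeed $|dv_{|V_1}|\leq|\nabla_\eps v|$, where the length is measured with $g_\eps$, so
\begin{equation}\label{sob}
\|v\|_{Q/(Q-1)}\leq C\int|\nabla_\eps v|\,dx .
\end{equation}

\subsection{Area growth}

\begin{thm}\label{growth}
Let $\G$ be a Carnot group of homogeneous dimension $Q$, with a left-invariant Riemannian metric. There exists $c>0$ such that, for all $R>0$, every hypersurface in $B(p,R)$ which contains $p$ and has mean curvature at most $1/R$ satisfies
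\[
\mu(B(p,R))\geq c\,R^{Q-1}.
\]
\end{thm}

The exponent is sharp. The gradient of a nonzero homomorphism $\G\to\R$ is left-invariant, hence divergence free and of constant length. So its kernel is minimal. Flowing along the unit normal for time $R$ shows that the kernel has area at most $\vol(B(0,2R))/R\leq CR^{Q-1}$ in $B(0,R)$, for $R\geq1$.

For boundaries which minimize perimeter, estimates of this kind follow from the isoperimetric inequality by De Giorgi's comparison argument, see \cite{LR} for Carnot groups. The area growth of minimal graphs in $\mathrm{Nil}_3$ is studied in \cite{MN}. The point of Theorem \ref{growth} is that no minimizing or stability property is assumed.

The proof goes by descent on the radius. If the area in a ball is too small, we find a smaller ball where the ratio $\mu(B(q,R))/R^{Q-1}$ is smaller still. The descent can only stop at a ball in which $\Sigma$ is thin, in the sense that its neighborhoods have small volume. Thin hypersurfaces are treated by thickening them and applying (\ref{sob}).

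\subsection{Thickening by left translations}\label{setting}

In this subsection and the next, $\eps\leq 1$, and $\Sigma$ is a hypersurface of finite area in $B_\eps(0,1)$, which contains $0$ and has mean curvature at most 1 for $g_\eps$. We normalize its $g_\eps$-area in the same way as the volume,
\[
m=\eps^{Q-n}\mu,\qquad m_0=m(B_\eps(0,1))>0 .
\]
Let $\Sigma'$ be the compact set $\{q\in\Sigma\,;\,d_\eps(0,q)\leq\frac12\}$, and put
\[
u(x)=\min_{q\in\Sigma'}|qx^{-1}| .
\]
This function is locally Lipschitz and vanishes exactly on $\Sigma'$. Its sublevel sets are unions of left translates of $\Sigma'$. It is an instance of the inf-convolutions used for viscosity solutions on Carnot groups, see \cite{Wang}.

By (\ref{dist}), we can fix $\rho\in(0,1]$ such that $d_c(0,x)<\frac18$ on the Euclidean ball $U=\{|x|<\rho\}$. Let $s\in(0,\frac18]$ be a parameter. For $x\in U$, we have $d_c(x,\gamma x)=d_c(0,x^{-1}\gamma x)$ and $|x^{-1}\gamma x|\leq C|\gamma|$. So there is $c_0\in(0,\rho]$, depending only on $(\G,g)$, such that $r=c_0s^\ell$ has the following property:
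\begin{equation}\label{near}
x\in U,\ |qx^{-1}|<r\quad\Longrightarrow\quad d_\eps(x,q)<s\ \textrm{ and }\ d_\eps(0,q)<\tfrac14 .
\end{equation}

\begin{lem}\label{div}
Let $W=\{x\in U\,;\,0<u(x)<r\}$. The unit vector field $\nu=\nabla_\eps u/|\nabla_\eps u|$ is defined almost everywhere in $W$, and
\[
-\int d\zeta(\nu)\,dx\leq\int\zeta\,dx
\]
for every Lipschitz function $\zeta\geq0$ with compact support in $W$.
\end{lem}

\proof
Locally in $W$, the functions $x\mapsto|qx^{-1}|$, $q\in\Sigma'$, have uniformly bounded second derivatives. So $u$ is locally semiconcave. At a point where $u$ is differentiable, its differential is that of one of these functions. Since $x\mapsto qx^{-1}$ is a diffeomorphism and $q$, $x$ range over bounded sets, there is $\sigma>0$, depending on $\eps$, such that $|\nabla_\eps u|>\sigma$ almost everywhere in $W$.

By Alexandrov's theorem, $u$ has a second order Taylor expansion $T$ at almost every $x\in W$. We claim that $H(T)(x)\leq1$. For $\eta>0$, the polynomial $\phi(x')=T(x')-\eta|x'-x|^2$ satisfies $\phi\leq u$ near $x$, with equality at $x$. Choose $q\in\Sigma'$ such that $\gamma=qx^{-1}$ has norm $u(x)$. By (\ref{near}), all points $q'\in\Sigma$ close to $q$ belong to $\Sigma'$. For such points,
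\[
\phi(\gamma^{-1}q')\leq u(\gamma^{-1}q')\leq|\gamma|=\phi(\gamma^{-1}q).
\]
Thus $q'\mapsto\phi(\gamma^{-1}q')$ has a local maximum on $\Sigma$ at $q$. Left translations are isometries, so Lemma \ref{max} gives $H(\phi)(x)\leq1$. Letting $\eta$ tend to 0 proves the claim.

It remains to pass from this pointwise inequality to the weak one. Let $\Phi$ be a smooth even convex function on $\R$ with $\Phi(t)=|t|$ for $|t|\geq\sigma$. For a covector $\xi$ at $x$, let $F(x,\xi)$ be the vector $\partial_\xi\,\Phi(|\xi|_{g_\eps})$. The map $F$ is smooth, $\partial_\xi F$ is positive semidefinite, and $F(x,du)=\nu$ almost everywhere. Let $u_j$ be Euclidean mollifications of $u$. On the support of $\zeta$, the $du_j$ are uniformly bounded and the Euclidean Hessians $D^2u_j$ are uniformly bounded above. Therefore the functions
\[
\dv\big(F(x,du_j)\big)=\tr\big(\partial_\xi F(x,du_j)\,D^2u_j\big)+(\dv_xF)(x,du_j)
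\]
are uniformly bounded above there. Here the Euclidean and Riemannian divergences coincide, since the volume elements are proportional. At every point $x$ with a Taylor expansion $T$, the first two derivatives of $u_j$ converge to those of $T$, so the displayed functions converge to $H(T)(x)\leq 1$. By dominated convergence and Fatou's lemma,
\[
-\int d\zeta(\nu)\,dx=\lim_{j\to\infty}\int\zeta\,\dv\big(F(x,du_j)\big)\,dx\leq\int\zeta\,dx .\qed
\]

Let $\beta$ be equal to 1 on $[0,r/4]$, to 0 on $[r/2,\infty)$, and affine in between. The function $b=\beta(u)$ plays the role of the characteristic function of the thickened hypersurface.

\begin{prop}[Cost of thickening]\label{cost}
For every Lipschitz function $\chi:U\to[0,1]$ with compact support,
\[
\int\chi\,|\nabla_\eps b|\,dx\leq Cm_0+\int b\,(|\nabla_\eps\chi|+\chi)\,dx .
\]
\end{prop}

\proof
Let $\psi_\eta$ be the function of $d_\eps(\cdot,\Sigma')$ which is 0 up to distance $\eta$, is 1 beyond distance $2\eta$, and is affine in between. Take a maximal $2\eta$-separated subset of $\Sigma'$. If $\eta$ is small enough, depending on $\eps$, then by (\ref{mono}) it has at most $\mu(B_\eps(0,1))/(c_n\eta^{n-1})$ points. The balls of radius $4\eta$ around them cover the $2\eta$-neighborhood of $\Sigma'$. For small $\eta$, each has $g_\eps$-volume at most $C\eta^n$, hence Lebesgue measure at most $C\eps^{Q-n}\eta^n$. As $|\nabla_\eps\psi_\eta|\leq1/\eta$, we obtain
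\[
\int|\nabla_\eps\psi_\eta|\,dx\leq Cm_0 .
\]
The function $\zeta=\chi\,b\,\psi_\eta$ has compact support in $W$. Since $\beta$ is nonincreasing, $-db(\nu)=|\nabla_\eps b|$ almost everywhere in $W$. Lemma \ref{div} gives
\[
\int\chi\psi_\eta|\nabla_\eps b|\,dx\leq\int b\,(|\nabla_\eps\chi|+\chi)\,dx+\int|\nabla_\eps\psi_\eta|\,dx .
\]
Now let $\eta$ tend to 0, keeping in mind that $b$ is constant near $\Sigma'$. \qed

\subsection{Treatment of thin hypersurfaces}

\begin{prop}[Thin hypersurfaces have large area]\label{thin}
There exist $s\in(0,\frac18]$ and $\kappa>0$, depending only on $(\G,g)$, with the following property. Let $\Sigma$ be as in \ref{setting}, with $\eps\leq s$. If
\[
m(B_\eps(q,s))\geq s^{Q-1}m_0\qquad\textrm{for all }q\in\Sigma',
\]
then $m_0\geq\kappa$.
\end{prop}

\proof
Let $k$ be a large number, to be fixed at the end, and $s=k^{-2Q}$. The constants $c$ and $C$ below do not depend on $k$.

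By assumption, a $2s$-separated subset of $\Sigma'$ has at most $s^{1-Q}$ points. So the $s$-neighborhood of $\Sigma'$ is covered by at most $s^{1-Q}$ balls of radius $3s$. By (\ref{ball}), its Lebesgue measure is at most $Cs$. By (\ref{near}), it contains $U\cap\{b>0\}$. Put
\[
\chi(x)=\max\{e^{-k|x|}-e^{-k\rho/2},0\},\qquad v=\chi\,b .
\]
H\"older's inequality yields
\begin{equation}\label{holder}
\int v\,dx\leq (Cs)^{1/Q}\,\|v\|_{Q/(Q-1)}\leq Ck^{-2}\,\|v\|_{Q/(Q-1)} .
\end{equation}
By (\ref{below}), $|\nabla_\eps\chi|+\chi\leq Ck\,(\chi+e^{-k\rho/2})$ on $U$. We combine the isoperimetric inequality (\ref{sob}) with Proposition \ref{cost},
\begin{eqnarray*}
\|v\|_{Q/(Q-1)}&\leq& C\int\big(\chi|\nabla_\eps b|+b|\nabla_\eps\chi|\big)\,dx\\
&\leq& Cm_0+Ck\int v\,dx+Cke^{-k\rho/2}.
\end{eqnarray*}
For large $k$, (\ref{holder}) allows us to absorb the middle term, and we are left with
\[
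\|v\|_{Q/(Q-1)}\leq Cm_0+Cke^{-k\rho/2}.
\]
On the other hand, $u(x)\leq|x|$ because $0\in\Sigma'$. On the Euclidean ball $\{|x|\leq r/4\}$ we thus have $b=1$, and also $\chi\geq\frac12$ for large $k$. Hence $\|v\|_{Q/(Q-1)}\geq c\,r^n$, where $r=c_0k^{-2Q\ell}$. Altogether,
\[
Cm_0\geq c\,k^{-2Q\ell n}-Cke^{-k\rho/2}.
\]
We fix $k$ so large that the right hand side is positive. \qed

\subsection{Proof of Theorem \ref{growth}}

We may assume that $\mu(B(p,R))$ is finite. Call a pair $(q,t)$ admissible if $q\in\Sigma$, $0<t\leq R$ and $B(q,t)\subset B(p,R)$. Then $\Sigma$ has mean curvature at most $1/t$ in $B(q,t)$. Set
\[
D(q,t)=t^{1-Q}\mu(B(q,t)).
\]
Let $s$ and $\kappa$ be given by Proposition \ref{thin}.

If $t\leq1/s$, then (\ref{mono}) gives $\mu(B(q,t))\geq c_n\min\{t,r_0\}^{n-1}$. Since $Q\geq n$, it follows that $D(q,t)\geq\kappa'$, with $\kappa'>0$ depending only on $(\G,g)$.

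If $t>1/s$, put $\eps=1/t$, translate $q$ to the origin and apply $\delta_\eps$. This is a homothety of ratio $\eps$ from $(B(q,t),g)$ onto $(B_\eps(0,1),g_\eps)$. The image of $\Sigma$ is as in \ref{setting}, and $m_0=\eps^{Q-n}\eps^{n-1}\mu(B(q,t))=D(q,t)$. Proposition \ref{thin} leaves two possibilities. Either $D(q,t)\geq\kappa$, or there is $q'\in\Sigma$ with $d(q,q')\leq t/2$ and $D(q',st)<D(q,t)$. In the second case, $(q',st)$ is again admissible.

Start from $(p,R)$ and repeat. After finitely many steps we reach a pair where $D\geq\min\{\kappa,\kappa'\}$. Since $D$ decreases at each step, $D(p,R)\geq\min\{\kappa,\kappa'\}$. \qed

\subsection{Hypersurfaces in pillars}

From now on, $n\geq 3$ and $\G=\Heis\times\R^{n-3}$, where $\Heis$ is the 3-dimensional Heisenberg group. In coordinates $(y,z)\in\R^{n-1}\times\R$, the product is
\[
(y,z)(y',z')=\big(y+y',\,z+z'+\tfrac12(y_1y_2'-y_2y_1')\big).
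\]
Here $\delta_t(y,z)=(ty,t^2z)$ and $Q=n+1$. We use the metrics
\[
g_\eps=|dy|^2+\frac{1}{\eps^2}\theta^2,\qquad \theta=dz-\tfrac12(y_1dy_2-y_2dy_1).
\]
They descend to the quotient by the central subgroup $\{0\}\times\Z$. Borrowing a word from \cite{NP}, we call \emph{pillars} the subsets
\[
P(t)=\{|y|<t\}\times\R/\Z
\]
of this quotient.

\begin{cor}\label{pillar}
For every $h>0$, there exists $c=c(n,h)>0$ such that, for all $\eps\leq1$, every hypersurface in $(P(3),g_\eps)$ which has mean curvature at most $h$ and meets $P(1)$ has area at least $c/\eps$.
\end{cor}

\proof
Choose $R\leq\min\{1,1/h\}$ so small that $g_1$-balls of radius $R$ in $\G$ inject into the quotient. So do $g_\eps$-balls of radius $R$, since $g_\eps\geq g_1$. Lift the hypersurface to $\{|y|<3\}\subset\G$, and pick a point $p$ on it with $|y(p)|<1$. The map $y$ is 1-Lipschitz, so $B_\eps(p,R)\subset\{|y|<3\}$. The map $\delta_{1/\eps}$ is a homothety of ratio $1/\eps$ from $g_\eps$ to $g_1$. By Theorem \ref{growth}, the area in $B_\eps(p,R)$ is at least
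\[
\eps^{n-1}\,c\,(R/\eps)^{Q-1}=c\,R^n/\eps .\qed
\]

\section{Proof of Theorem \ref{main}}

\subsection{A function with critical circles}

The level sets of a function can be made mean convex near a nondegenerate critical point of index at most $n-2$. Such functions are classical barriers for minimal hypersurfaces, see \cite{GromovPS}. We trade the remaining critical points for circles, in the spirit of Asimov's round handles, \cite{Asimov}.

\begin{lem}\label{function}
There exist a smooth function $f:M\to[0,1]$ and finitely many disjoint embedded copies of the closure of $P(4)$ in $M$, with the following properties.
\begin{itemize}
\item On each copy, $f$ depends only on $y$, and its critical set is the circle $\{y=0\}$.
\item All other critical points of $f$ are nondegenerate, of index at most $n-2$.
\end{itemize}
\end{lem}

\proof
Start with a Morse function $f$. A critical point $p$ of index $n-1$ or $n$ has index at least 2. So near $p$ there are coordinates $(v,w)\in\R^2\times\R^{n-2}$, defined for $|v|^2+|w|^2<2\tau$, in which
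\[
f=f(p)-|v|^2+3\sum_j\pm w_j^2 .
\]
Choose a smooth function $\psi$ on $[0,\infty)$ which vanishes on $[\tau,\infty)$, such that $0\leq\psi'\leq2$, $\psi'(0)=2$, and $\psi'$ takes the value 1 at a single point $\tau_0$. Add $\psi(|v|^2+|w|^2)$ to $f$. The partial derivatives of the new function are $2(\psi'-1)v$ and $2(\psi'\pm3)w_j$. Its critical set in the chart therefore consists of the origin and of the circle $\{|v|^2=\tau_0,\ w=0\}$. At the origin, its quadratic part is $|v|^2+\sum(2\pm3)w_j^2$, so the index has dropped by 2. Near the circle, take as coordinates $z=\arg(v)/2\pi$ and $y=\lambda\,(|v|-\sqrt{\tau_0},w)$, with $\lambda$ large. The new function does not depend on $z$.

Do this in disjoint charts at all critical points of index $n-1$ or $n$. Finally, compose with an increasing affine map so that the values lie in $[0,1]$. \qed

\medskip
We denote by $P_i(t)$, $t\leq 4$, the pillars embedded in $M$. Around each isolated critical point $p$, choose a chart $U_p=\{|x|<1\}$ in which
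\[
f=f(p)+\lambda_p\Big(nx_1^2+nx_2^2+\sum_{j\geq3}\pm x_j^2\Big),\qquad\lambda_p>0 .
\]
We take these charts relatively compact in larger charts of the same kind, which are disjoint from each other and from the closed pillars. Fix a metric $g$ on $M$ which is equal to $g_1$ on every $P_i(4)$ and to $|dx|^2$ on every $U_p$. Away from the critical set, let $N=\nabla f/|\nabla f|$. Gradients, norms and divergences without subscript now refer to $g$.

In $U_p$, the trace of $\Hess f$ on any hyperplane is at least $2\lambda_p(n-(n-2))=4\lambda_p$, and $|\nabla f|\leq2n\lambda_p|x|$. Hence
\begin{equation}\label{chart}
\dv N\geq\frac{2}{n|x|}\qquad\textrm{in }U_p\setminus\{p\}.
\end{equation}
The complement of all the $U_p$ and $P_i(1)$ is compact and contains no critical point. So we can fix $K>0$ such that, on this complement,
\begin{equation}\label{K}
\dv N+(n-1)K|\nabla f|\geq1 .
\end{equation}
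From now on, $c$ and $C$ may depend on $M$, $f$, $g$ and $K$, but never on $\eps$.

\subsection{Stretching the level sets}

We extend $g_\eps$ from the pillars to $M$. The sign of the mean curvature of a foliation depends only on the area element of the leaves and on the normal direction, a remark which goes back to Rummler and Sullivan, \cite{Sullivan}. We therefore multiply the area element of all level sets of $f$ by $1/\eps$, and keep the direction of $N$.

Let $\Lambda=\eps^{-1/(n-1)}$, and assume $\eps$ so small that $\Lambda\geq2$. Let $b_p=\{|x|\leq1/\Lambda\}\subset U_p$. Choose a smooth function $a:M\to[1,\Lambda]$ which equals $\Lambda$ near each $p$ and equals 1 outside the balls $b_p$. Then
\begin{equation}\label{a}
a\,|x|\leq1\qquad\textrm{in }U_p .
\end{equation}
Define a metric $\tilde g_\eps$ by multiplying $g$-lengths in mutually orthogonal subspaces, as follows.
\begin{itemize}
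\item Outside the pillars $P_i(4)$, multiply by $a$ along $N$ and by $\Lambda$ on $\ker df$. Near an isolated critical point this gives $\Lambda^2g$, which is smooth.
\item In $P_i(4)$, the field $\partial_z$ is orthogonal to $\ker\theta$ and $df(\partial_z)=0$. So, for $y\neq0$, the tangent space is the orthogonal sum of $\R N$, $\R\partial_z$ and $E=\ker\theta\cap\ker df$, and $\ker\theta=\R N\oplus E$. Let $\alpha$ be a smooth function of $|y|$, equal to 1 for $|y|\leq3$ and to $\frac1{n-1}$ near $|y|=4$. Multiply by 1 along $N$, by $\eps^{-\alpha}$ along $\partial_z$, and by $\eps^{-(1-\alpha)/(n-2)}$ on $E$. On $P_i(3)$ this gives $g_\eps$, which is smooth across the circle.
\end{itemize}
The two prescriptions agree near $|y|=4$. The metric we are after is, up to a constant factor,
\[
G_\eps=e^{2Kf}\,\tilde g_\eps .
\]
Since $\dim E=n-2$, its volume element is
\begin{equation}\label{volel}
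d\vol_{G_\eps}=\frac{a}{\eps}\,e^{nKf}\,d\vol_g .
\end{equation}

\begin{prop}[Mean convexity]\label{convex}
Let $h_0=e^{-K}/n$. At every regular point of $f$ outside the pillars $P_i(1)$, the mean curvature $H(f)$, computed for $G_\eps$, is at least $2h_0$.
\end{prop}

\proof
The $G_\eps$-unit normal to the level sets is $e^{-Kf}a^{-1}N$. By (\ref{volel}), its $G_\eps$-divergence is
\[
H(f)=\frac{e^{-nKf}}{a}\,\dv\big(e^{(n-1)Kf}N\big)=\frac{e^{-Kf}}{a}\big(\dv N+(n-1)K|\nabla f|\big).
\]
In $U_p$, this is at least $2e^{-K}/n$ by (\ref{chart}) and (\ref{a}). Elsewhere $a=1$, and it is at least $e^{-K}$ by (\ref{K}). \qed

\subsection{Volume and diameter}

\begin{prop}\label{size}
The metrics $G_\eps$ satisfy
\[
\frac{c}{\eps}\leq\vol(M,G_\eps)\leq\frac{C}{\eps},\qquad\diam(M,G_\eps)\leq C .
\]
\end{prop}

\proof
The volume bounds follow from (\ref{volel}) and (\ref{a}), since $1/|x|$ is integrable. As $0\leq f\leq1$, it suffices to bound the diameter of $\tilde g_\eps$.

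We first consider a pillar. Radial segments with $z$ constant are tangent to $\ker\theta$, so each point in the closure of $P_i(1)$ is within distance 1 of the circle $\{y=0\}$. A round circle through the origin of the $(y_1,y_2)$-plane, enclosing an area $t\leq1$, lifts to a curve tangent to $\ker\theta$ along which $z$ changes by $t$. This curve stays in $P_i(3)$ and has length at most $2\sqrt\pi$. So the closure of $P_i(1)$ has diameter at most $2+2\sqrt\pi$ in $(M,\tilde g_\eps)$. Each ball $b_p$ has diameter at most 2, since $\tilde g_\eps\leq\Lambda^2g$ there.

Next, we join an arbitrary point to a pillar. Follow the flow of $N$ until it reaches the closure of some $P_i(1)$, or some ball $b_p$. This happens in finite time, since $f$ increases and has no critical point elsewhere. In the second case, move inside $b_p$ to a point where $f_{|b_p}$ is maximal, and resume the flow. The path never returns to that ball, so it ends in the closure of a pillar $P_i(1)$.

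Along the arcs of flow lines, $a=1$, so their $\tilde g_\eps$-length is their $g$-length $\int df/|\nabla f|$. The intervals of values taken by $f$ on these arcs do not overlap. In $U_p$ one has $|\nabla f|^2\geq4\lambda_p|f-f(p)|$, and $|\nabla f|\geq c$ outside the $U_p$ and the $P_i(1)$. So the total length of the arcs is at most
\[
C\int_0^1\Big(1+\sum_p|t-f(p)|^{-1/2}\Big)\,dt\leq C .
\]
Thus $M$ is covered by the $C$-neighborhoods of the $P_i(1)$. Their number does not depend on $\eps$ and $M$ is connected, whence the bound. \qed

\subsection{Trapping hypersurfaces}

\begin{prop}\label{trap}
Every hypersurface in $(M,G_\eps)$ with mean curvature at most $h_0$ has area at least $c/\eps$.
\end{prop}

\proof
Let $q$ be a point of the compact set $\Sigma$ where $f_{|\Sigma}$ is maximal. It is not an isolated critical point of $f$. Indeed, at such a point the Hessian of $f$ does not depend on the metric, and $G_\eps$ is proportional to $g$, so the Hessian has positive trace on all hyperplanes, against Lemma \ref{max}. By the same lemma and Proposition \ref{convex}, $q$ is not a regular point outside the $P_i(1)$ either. Therefore $\Sigma$ meets some $P_i(1)$.

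On $P_i(3)$, we have $G_\eps=e^{2Kf}g_\eps$. Let us view $\Sigma$ as a hypersurface in $(P_i(3),g_\eps)$, with area measure $\mu$. Its $G_\eps$-area measure is $e^{(n-1)Kf}\mu\geq\mu$. For a compactly supported vector field $X$, the first variation of $G_\eps$-area along $e^{-(n-1)Kf}X$ equals
\[
\int\Big(\dv_\Sigma X+(n-1)K\,df(X^\perp)\Big)\,d\mu ,
\]
where the tangential divergence and the normal component $X^\perp$ refer to $g_\eps$. By assumption, its absolute value is at most $h_0\int e^{Kf}|X|_{g_\eps}\,d\mu$. Since $f$ depends only on $y$, the norm $|df|_{g_\eps}=|\nabla f|$ does not depend on $\eps$. So $\Sigma$ has mean curvature at most
\[
h=h_0e^K+(n-1)K\max_M|\nabla f|
\]
in $(P_i(3),g_\eps)$, and Corollary \ref{pillar} applies. \qed

\medskip
To finish, multiply lengths by $t=\vol(M,G_\eps)^{-1/n}$. By Proposition \ref{size}, $c\,\eps^{1/n}\leq t\leq C\eps^{1/n}$. The metric $t^2G_\eps$ has volume 1 and diameter at most $C\eps^{1/n}$. By Proposition \ref{trap}, every hypersurface whose mean curvature for this metric is at most $h_0/t\geq c\,\eps^{-1/n}$ has area at least
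\[
c\,\frac{t^{n-1}}{\eps}\geq c\,\eps^{-1/n}.
\]
For $\eps$ small enough, $t^2G_\eps$ has all the properties stated in Theorem \ref{main}. \qed

\noindent
Keywords: Minimal hypersurface, curvature-free bound, area growth, Carnot group, isoperimetric inequality.

\medskip\noindent
Mathematics Subject Classification: 53C42, 53C23, 53C17, 49Q20.

\end{document}
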